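# No strong solutions for the nondegenerate stochastic heat equation below Hölder exponent 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equation $\partial_tu=\frac12\partial_x^2u+\sigma(u)\dot W$, driven by space-time white noise, has a pathwise unique strong solution when $\sigma$ is $3/4$-Hölder. The known counterexamples below this exponent use coefficients that vanish. We show that keeping $\sigma$ away from zero does not lower the threshold. For an explicit $\sigma$ that is bounded, bounded away from zero, and Hölder of every order below $3/4$, there is no strong solution and pathwise uniqueness fails. For each $\gamma<3/4$ the same holds for an open dense set of nondegenerate $\gamma$-Hölder coefficients. In all these cases the conditional law of the solution on any space-time rectangle, given the entire noise, has no atoms.

## 1. Introduction

Consider, in one space dimension,

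$$\partial_tu=\tfrac12\partial_x^2u+\sigma(u)\dot W. \tag{1}$$

We call $\sigma$ *nondegenerate* if $0<\sigma_-\le\sigma\le\sigma_+<\infty$ for some constants $\sigma_\pm$.

### 1.1 Previous results

- Mytnik and Perkins [MP] proved pathwise uniqueness on the line for $\gamma$-Hölder $\sigma$ with $\gamma>3/4$. Li, Xiong and Yang [LXY] recently proved pathwise uniqueness and strong existence at $\gamma=3/4$.
- Mueller, Mytnik and Perkins [MMP] constructed a nonzero solution started from zero for $\sigma(u)=|u|^\gamma$, $\gamma<3/4$. The recent preprint [SBM] gives pathwise nonuniqueness among nonnegative solutions for $\sigma(u)=\sqrt u$. Both coefficients vanish at zero.
- Nondegeneracy does restore uniqueness *in law* below $3/4$. Han proved this for $\gamma>2/3$ in [H1]. In [H2, Theorem 1.1] he proved weak existence and uniqueness in law on the torus for every $\gamma>0$ and every initial value in $L^2$.

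This leaves open whether nondegeneracy also restores pathwise uniqueness and strong existence for some $\gamma<3/4$. The fact that the example of [MMP] does not cover nondegenerate coefficients is pointed out in [BP] and [H1], and strong well-posedness is explicitly left aside in [H2]. To my knowledge, no nondegenerate counterexample was known for any Hölder exponent. For one-dimensional SDEs, where the threshold is $1/2$, the corresponding question was settled by Barlow [B] in 1982.

### 1.2 New results

Let $\Lambda$ be the line, the torus or an open interval. Let $0<T\le\infty$ and $O=(0,T)\times\Lambda$. Put

$$H=\partial_t-\tfrac12\partial_x^2,\qquad H^*=-\partial_t-\tfrac12\partial_x^2 .$$

A *solution* is a pair $(u,W)$ on a filtered probability space, where $W$ is a space-time white noise for the filtration, $u$ is adapted and continuous on $O$, and

$$\int_O u\,H^*\varphi=\int_O\varphi\,\sigma(u)\,dW\quad\text{a.s., for each }\varphi\in C_c^\infty(O). \tag{2}$$

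The usual weak and mild solutions satisfy (2), whatever their initial and boundary conditions. A solution is *strong* if $u$ is adapted to the completed filtration of $W$. A *rectangle* is a compact space-time rectangle with nonempty interior.

All logarithms are to base 2. A *gauge* is one of the following functions on $(0,1]$:

$$\omega(r)=r^\gamma\quad(0<\gamma<3/4),\qquad\text{or}\qquad \omega(r)=\omega_*(r):=r^{3/4}\,2^{(\log(1/r))^{2/3}}.$$

Write $\operatorname{osc}_I f=\sup_If-\inf_If$.

**Hypothesis (H).** The coefficient $\sigma$ is nondegenerate, and there are a gauge $\omega$ and a constant $A>0$ such that, for all intervals $I$ of sufficiently small length $r$,

$$(\log(1/r))^{-A}\,\omega(r)\le\operatorname{osc}_I\sigma\le(\log(1/r))^{A}\,\omega(r).$$

**Theorem 1.** *Assume (H), and let $(u,W)$ be any solution.*

1. *For every rectangle $R\subset O$, the conditional law of $u|_R$ given $W$ almost surely has no atoms. In particular, no solution is strong.*
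2. *On some filtered probability space there are two solutions driven by the same white noise, each having together with this noise the law of $(u,W)$, whose coincidence set almost surely has empty interior.*

The two solutions in part 2 inherit any deterministic initial value, boundary condition or growth condition satisfied by $u$. Pathwise uniqueness therefore fails for all deterministic data for which a weak solution exists.

**Theorem 2.**

1. *Let $\omega$ be a gauge, $\lambda>1$ and $c_0>\sum_{n\ge0}\omega(\lambda^{-n})$. Then (H) holds for*
$$\sigma(x)=c_0+\sum_{n\ge0}\omega(\lambda^{-n})\cos(\lambda^nx).$$
*For $\omega=\omega_*$, this function is $\gamma$-Hölder for every $\gamma<3/4$.*
2. *For each $\gamma\in(0,3/4)$, hypothesis (H) holds on an open dense subset of the nondegenerate $\gamma$-Hölder functions, with the norm $\|\sigma\|_\infty+[\sigma]_\gamma$.*

Together with [LXY], this gives a sharp dichotomy on the line. If $\gamma\ge3/4$, every nondegenerate $\gamma$-Hölder coefficient gives a pathwise unique strong solution. If $\gamma<3/4$, an open dense set of them gives no strong solution from any initial value.

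On the torus, [H2] shows that our equations have a weak solution, unique in law, from every initial value in $L^2$. (The different normalization of the Laplacian there is removed by a time change.) They are thus weakly well posed but have no strong solution.

### 1.3 Method and credit

The starting point is an idea of Li and Scheutzow [LS], who used it to disprove strong completeness for SDEs with bounded smooth coefficients. A nondegenerate noise sweeps a solution through the phases of a rapidly oscillating coefficient. As a result, solutions driven by the *same* noise behave as if their noises were partly independent. This effect can be iterated over rapidly separating scales, with many trials at each scale and summable failure probabilities.

We apply this idea to the difference $D=u-v$ of two solutions whose noises have correlation $1-\delta$. Let $Q(B)$ be the quadratic variation of the noise driving $D$ in a parabolic ball $B$ of radius $\ell$. We show that, uniformly in $\delta$, it is unlikely that $D$ is small on $B$ and $Q(B)\lesssim\ell^6$. Ignoring subpolynomial factors, the argument has two steps.

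- **Oscillation.** On average, $|\sigma(u)-\sigma(v)|$ is at least of order $\omega_*(|D|)$. So $Q(B)\lesssim\ell^6$ forces $\int|D|\ll\ell^5$ on the middle of $B$. This step replaces the homogenization lemma of [LS], and it is where $3/4$ enters.
- **Many trials.** Divide $B$ into about $n^3$ balls of radius $\ell/n$. Each carries a martingale, whose local time at zero is typically at least $(\ell/n)^3$ by induction. These local times add up to $\ell^3$. The first step makes the terminal values of the martingales negligible, so Tanaka's formula forces $Q(B)\gtrsim\ell^6$.

Several other ingredients have precedents. The coupling is a variant of the Yamada–Watanabe construction [YW]. Detecting extra randomness by slightly perturbing the noise goes back to Tsirelson [T]; see also Le Jan and Raimond [LR]. The improved regularity of $D$ where its noise coefficient is small is central in [MPS] and [MP]. Accumulating many small excursions is also the mechanism in [MMP].

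The proofs below use only standard stochastic calculus [RY, W].

### 1.4 Notation

For $z=(t,x)$ and $z'=(t',x')$, let

$$d(z,z')=\max(|t-t'|^{1/2},|x-x'|).$$

The closed ball $B(z,\rho)$ in this metric has volume $4\rho^3$. It suffices to prove Theorem 1(1) for small rectangles, so on the torus we work in a coordinate chart.

Fix a smooth function $\phi$ with $0\le\phi\le1$, supported in the interior of $B(0,1)$ and equal to 1 on $B(0,1/2)$. The *bump* of a ball of radius $\rho$ is the corresponding parabolically rescaled translate $\varphi$ of $\phi$. It satisfies $|H^*\varphi|\le C\rho^{-2}$ and $\int H^*\varphi=0$.

For a continuous martingale $N$ starting at zero we use the inequality

$$\mathbf P\big(|N_t|\ge a,\ \langle N\rangle_t\le b\big)\le2e^{-a^2/(2b)}. \tag{3}$$

Constants $c,C>0$ may change from line to line. They never depend on the parameters $\delta,j,k,m$ used below. Hypothesis (H) is in force in Sections 2–7.

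## 2. The coefficient

Every gauge has the following properties.

- The function $\omega(r)/r^{3/4}$ is nonincreasing.
- For some $\eta\in(0,1)$, the function $\omega(r)/r^\eta$ is nondecreasing for small $r$.
- For small $r$, $\omega(r)\ge\omega_*(r)$.

We fix such an $\eta$.

**Lemma 3.** *There are an integer $\nu\ge1$ and numbers $w_m$ such that the following holds for all large integers $m$, with $r=2^{-m}$.*

- **(a)** $m^{-\nu}\omega(r)\le w_m\le\omega(r)$.
- **(b)** *If $r\le|h|\le2r$, every closed interval of length $m^\nu r$ contains a point $b$ with $|\sigma(b)-\sigma(b-h)|\ge4w_m$.*
- **(c)** *If $|x-y|\le m^{-\nu}r$, then $|\sigma(x)-\sigma(y)|\le w_m$.*

*Proof.* Choose integers $p,\nu$ with $p\eta>2A$ and $\nu\eta>p+A$. Set $w_m=\frac14m^{-p}\omega(r)$. Since $\nu>p$, (a) holds for large $m$.

All lengths used below are at least $r^2$, so the logarithms in (H) are at most $2m$. On an interval of length $m^{-\nu}r$, the oscillation of $\sigma$ is at most $(2m)^Am^{-\nu\eta}\omega(r)\le w_m$. This proves (c).

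For (b), take a closed subinterval of length $m^pr$. It contains points $x,y$ with

$$|\sigma(x)-\sigma(y)|\ge(2m)^{-A}m^{p\eta}\omega(r).$$

Label them so that $x-y$ has the sign of $h$. Walk from $x$ towards $y$ in steps of $-h$ until the remaining distance is less than $|h|$. There are at most $m^p$ steps. Over the remaining distance $\sigma$ changes by at most $(2m)^A\omega(2r)\le2(2m)^A\omega(r)$. Hence some step changes $\sigma$ by at least

$$m^{-p}\big[(2m)^{-A}m^{p\eta}-2(2m)^A\big]\omega(r),$$

which is at least $4w_m$ for large $m$. ∎

## 3. Paths of a single solution

Let $\Gamma$ be the heat kernel, extended by zero to $t\le0$. Choose a smooth function $\chi$, supported in the interior of $B(0,1)$ and equal to 1 near the origin. Put $K=\chi\Gamma$. Then $HK=\delta_0-\psi$, where $\delta_0$ is the Dirac mass and $\psi$ is smooth and supported in $B(0,1)$. Define

$$K_\rho(t,x)=\rho^{-1}K(t/\rho^2,x/\rho),\qquad\psi_\rho(t,x)=\rho^{-3}\psi(t/\rho^2,x/\rho).$$

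By scaling, $HK_\rho=\delta_0-\psi_\rho$ and, for $d(y,y')\le\rho$,

$$\|K_\rho\|_{L^2}^2=C\rho,\qquad\|\psi_\rho(y-\cdot)-\psi_\rho(y'-\cdot)\|_{L^1}\le C\,\frac{d(y,y')}{\rho}. \tag{4}$$

If $B(y,\rho)\subset O$, every solution satisfies

$$u(y)=(\psi_\rho*u)(y)+\int K_\rho(y-\cdot)\,\sigma(u)\,dW\quad\text{a.s.} \tag{5}$$

To see this, apply (2) to mollifications of $K_\rho(y-\cdot)$. The left side of (2) converges because $u$ is continuous. The right side converges in $L^2$ because $\sigma$ is bounded and $K_\rho\in L^2$.

**Lemma 4.** *Let $(u,W)$ be a solution and $R\subset O$ a rectangle. Almost surely there is $\rho_*>0$ such that*

$$\frac{\sqrt\rho}{\log(1/\rho)}\le\operatorname{osc}_{B(z,\rho)}u\le\sqrt\rho\,\log(1/\rho)\qquad\text{for all }z\in R,\ 0<\rho\le\rho_*. \tag{6}$$

*Proof. Upper bound.* Apply (5), with a fixed small radius $\rho_0$, on a rectangle slightly larger than $R$. The term $\psi_{\rho_0}*u$ is smooth. Let $V=u-\psi_{\rho_0}*u$, which is continuous.

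The standard $L^2$ estimate for heat kernel increments and the smoothness of $\chi$ give

$$\|K_{\rho_0}(z-\cdot)-K_{\rho_0}(z'-\cdot)\|_{L^2}^2\le C\,d(z,z').$$

By (3),

$$\mathbf P\big(|V(z)-V(z')|>a\sqrt{d(z,z')}\big)\le2e^{-ca^2}.$$

The lattice $4^{-j}\mathbb Z\times2^{-j}\mathbb Z$ has $O(8^j)$ neighbouring pairs in the rectangle. By Borel–Cantelli, almost surely all the corresponding increments of $V$ are at most $C\sqrt j\,2^{-j/2}$ for large $j$. Dyadic chaining gives $\operatorname{osc}_{B(z,\rho)}V\le C\sqrt{\rho\log(1/\rho)}$ for small $\rho$, uniformly in $z\in R$. This implies the upper bound.

*Lower bound.* Fix $z\in R$ and a large integer $j$, and let $s=2^{-j}/j$. The ball $B(z,2^{-j})$ contains $j^2$ balls of radius $s$ that occupy consecutive time intervals. Let $\varphi_i$ be their bumps and put $\xi_i=\int\varphi_i\sigma(u)\,dW$.

Condition on the past at the start of the $i$-th time interval. The second moment of $\xi_i$ is then at least $cs^3$, by nondegeneracy. Its fourth moment is at most $Cs^6$, by the Burkholder–Davis–Gundy inequality. By the Paley–Zygmund inequality, $|\xi_i|\ge cs^{3/2}$ with conditional probability at least $c$.

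On the other hand, (2) gives

$$|\xi_i|=\Big|\int(u-u(z))\,H^*\varphi_i\Big|\le Cs\operatorname{osc}_{B(z,2^{-j})}u.$$

Successive conditioning therefore yields

$$\mathbf P\Big(\operatorname{osc}_{B(z,2^{-j})}u<c\sqrt{2^{-j}/j}\Big)\le e^{-cj^2}.$$

Sum over a $2^{-j}$-net of $R$ with $O(8^j)$ points and apply Borel–Cantelli. Every ball with centre in $R$ and radius $\rho\in[2^{1-j},2^{2-j})$ contains a ball of radius $2^{-j}$ centred at a point of this net. The lower bound follows. ∎

## 4. Two solutions with correlated noises

Fix a solution. Using an orthonormal basis of $L^2(\Lambda)$, identify its noise with a sequence of independent Brownian motions. This sequence takes values in a Polish space $\mathcal W$; call its law $\mu$. Let $\pi(w,du)$ be a regular conditional law of $u\in C(O)$ given $W=w$.

For $\delta\in[0,1]$, define a probability measure on $\mathcal W^2\times C(O)^2$ by

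$$\mathbf P_\delta=\mu(dw)\,\mu(d\tilde w)\,\pi(w,du)\,\pi(w',dv),\qquad w'=(1-\delta)w+\sqrt{2\delta-\delta^2}\,\tilde w.$$

Denote the coordinates by $W,\tilde W,u,v$, and define $W'$ by the same formula as $w'$. Both $(u,W)$ and $(v,W')$ have the law of the given solution. We use the usual augmentation of the filtration generated by the four coordinates.

**Lemma 5.** *Under $\mathbf P_\delta$, the noises $W$ and $\tilde W$ are independent white noises for this filtration, and $(u,W)$ and $(v,W')$ are solutions.*

*Proof.* Let $U_1,U_2\subset C(O)$ be Borel sets determined by the values at times at most $t$. For the given solution, the increments of the noise after $t$ are independent of the joint past of the solution and the noise. So $\pi(w,U_i)$ agrees $\mu$-almost everywhere with a function of $w|_{[0,t]}$.

Let $F$ be a bounded function of $(W,\tilde W)|_{[0,t]}$, and let $F'$ be a bounded function of the increments of $(W,\tilde W)$ after $t$. Then

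$$\begin{aligned}\mathbf E_\delta[1_{U_1}(u)1_{U_2}(v)FF']&=\mathbf E[\pi(W,U_1)\pi(W',U_2)FF']\\&=\mathbf E_\delta[1_{U_1}(u)1_{U_2}(v)F]\;\mathbf E F'.\end{aligned}$$

This proves the first assertion, which is preserved by the usual augmentation.

The integrand in (2) is bounded, continuous and adapted, so the stochastic integral is an $L^2$ limit of Riemann sums. Hence (2) depends only on the joint law of the field and its noise, and it holds for both pairs. ∎

Put

$$D=u-v,\qquad g=\sigma(u)-\sigma(v),\qquad q=g^2+2\delta\,\sigma(u)\sigma(v),\qquad Q(B)=\int_Bq.$$

For deterministic $f\in L^2(O)$ with compact support, define the continuous martingale

$$Z_t(f)=\int_{(0,t]\times\Lambda}f\,\sigma(u)\,dW-\int_{(0,t]\times\Lambda}f\,\sigma(v)\,dW',$$

and write $Z(f)$ for its terminal value. Since the noises have correlation $1-\delta$,

$$\langle Z(f),Z(f')\rangle_t=\int_{(0,t]\times\Lambda}ff'q. \tag{7}$$

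Equations (2) and (5) give

$$Z(\varphi)=\int D\,H^*\varphi,\qquad D(y)=(\psi_\rho*D)(y)+Z\big(K_\rho(y-\cdot)\big). \tag{8}$$

Now fix a rectangle $R\subset O$ and a small *deterministic* $\rho_*>0$. Let $G$ be the event that both $u$ and $v$ satisfy (6). Their marginal laws do not depend on $\delta$, so Lemma 4 gives

$$\sup_\delta\mathbf P_\delta(G^c)\le\beta(\rho_*),\qquad\text{where }\beta(\rho_*)\to0\text{ as }\rho_*\to0. \tag{9}$$

Define

$$\ell_k=2^{-k^2},\qquad a_k=(k!)^6\,\ell_k^3.$$

A *$k$-ball* is a ball of radius $\ell_k$ contained in $R$. A $k$-ball $B$ is *quiet* if

$$Q(B)\le a_k^2\qquad\text{and}\qquad\sup_B|D|\le\ell_k^{2/3}.$$

Since $q\ge2\delta\sigma_-^2$, a $k$-ball can be quiet only if

$$8\sigma_-^2\,\delta\le(k!)^{12}\ell_k^3. \tag{10}$$

In the next two sections, "large $k$" means $k\ge k_0$, where $k_0$ depends on $\sigma$, $R$ and $\rho_*$, **but not on $\delta$**.

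## 5. The difference is very small in a quiet ball

**Proposition 6.** *Let $k$ be large, let $B$ be a $k$-ball, and let $B'$ be the concentric ball of radius $\ell_k/2$. There is an event $E_B$ with $\mathbf P_\delta(E_B)\le k^{-2}$ such that, on $(G\cap\{B\text{ quiet}\})\setminus E_B$,*

$$\sup_{B'}|D|\le\ell_{k+1}^{2/3},\qquad\int_{B'}|D|\le\ell_k^3\,\ell_{k+1}^2. \tag{11}$$

*Proof.* Write $\ell=\ell_k$. We study the level sets

$$S_m=\{z\in B':2^{-m}\le|D(z)|<2^{1-m}\}$$

for integers $m$ in the range

$$\tfrac23k^2\le m\le\tfrac52k^2. \tag{12}$$

If $B$ is quiet, every point of $B'$ outside these sets satisfies $|D|<2\ell^{5/2}$.

For $m$ in the range (12), set

$$r=2^{-m},\qquad s=m^{-\nu-1}r,$$

$$\rho_1=m^{-2\nu-6}r^2,\qquad\rho_2=m^{2\nu+4}r^2,\qquad\rho_3=m^{6\nu+14}r^2.$$

We have $\ell^{5/2}\le r\le\ell^{2/3}$. So, for large $k$,

$$r^3\le\rho_1\le\rho_2\le\rho_3/3,\qquad3\rho_3\le\min(\ell/2,\rho_*).$$

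In particular $B(z,3\rho_3)\subset B$ for $z\in B'$, and $\log(1/\rho_i)\le3m$. On $G$, (6) gives the following for every $z\in B$:

$$\operatorname{osc}_{B(z,\rho_1)}u\le s,\qquad\operatorname{osc}_{B(z,\rho_1)}v\le s, \tag{13}$$

$$\operatorname{osc}_{B(z,\rho_2)}u\ge m^\nu r,\qquad\operatorname{osc}_{B(z,2\rho_3)}D\le Cm\sqrt{\rho_3}. \tag{14}$$

**Step 1: the exceptional event.** For each $m$, choose a deterministic $\rho_1$-net of $B$ with at most $C\rho_1^{-3}\le C2^{9m}$ points. Let $E_B$ be the event that, for some $m$ in (12) and some point $y$ of its net with $B(y,\rho_3)\subset B$,

$$\sup_{B(y,\rho_3)}q\le r^\eta\qquad\text{and}\qquad\big|Z(K_{\rho_3}(y-\cdot))\big|>s.$$

We also include in $E_B$ the null event on which (8) fails at one of these finitely many points.

By (4) and (7), the first condition bounds the quadratic variation of $Z(K_{\rho_3}(y-\cdot))$ by $Cr^\eta\rho_3$. Hence (3) gives, for large $k$,

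$$\mathbf P_\delta(E_B)\le\sum_{m\ge2k^2/3}C2^{9m}\exp\big(-c\,m^{-8\nu-16}\,2^{\eta m}\big)\le k^{-2}.$$

For the rest of the proof we work on $(G\cap\{B\text{ quiet}\})\setminus E_B$.

**Step 2: if $z\in S_m$, then $|g|\ge3w_m$ somewhere in $B(z,2\rho_3)$.** Suppose instead that $|g|<3w_m$ throughout this ball. We have $w_m\le\omega(r)\le Cr^\eta$ and $r\ge\ell^{5/2}$. Together with (10), this gives, for large $k$,

$$q\le9w_m^2+2\delta\sigma_+^2\le Cr^{2\eta}+C(k!)^{12}\ell^3\le r^\eta\qquad\text{on }B(z,2\rho_3).$$

Let $z'\in B(z,\rho_2)$. Choose net points $y$ and $y'$ within distance $\rho_1$ of $z$ and $z'$ respectively. Then $d(y,y')\le3\rho_2$, and the balls of radius $\rho_3$ about $y$ and $y'$ lie in $B(z,2\rho_3)$.

Apply (8) at $y$ and $y'$ with $\rho=\rho_3$. Since $E_B$ does not occur, each of the two stochastic terms has absolute value at most $s$.

The kernel $\psi_{\rho_3}(y-\cdot)-\psi_{\rho_3}(y'-\cdot)$ has integral zero. By (4) and (14),

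$$|(\psi_{\rho_3}*D)(y)-(\psi_{\rho_3}*D)(y')|\le C\,\frac{\rho_2}{\rho_3}\,m\sqrt{\rho_3}=Cm^{-\nu-2}r\le s.$$

By (13), $|D(z)-D(y)|\le2s$ and $|D(z')-D(y')|\le2s$. Adding these bounds,

$$|D(z')-D(z)|\le7s\le m^{-\nu}r\qquad\text{for all }z'\in B(z,\rho_2). \tag{15}$$

By (14) and continuity, the image of $B(z,\rho_2)$ under $u$ is a closed interval of length at least $m^\nu r$. Apply Lemma 3(b) with $h=D(z)$. It gives $z'\in B(z,\rho_2)$ with

$$|\sigma(u(z'))-\sigma(u(z')-h)|\ge4w_m.$$

By (15), $v(z')=u(z')-D(z')$ is within $m^{-\nu}r$ of $u(z')-h$. Lemma 3(c) then gives $|g(z')|\ge3w_m$, a contradiction.

**Step 3: the size of the level sets.** Let $z\in S_m$, and let $z''\in B(z,2\rho_3)$ satisfy $|g(z'')|\ge3w_m$. By (13) and Lemma 3(c), $|g|\ge w_m$ on $B(z'',\rho_1)$. Therefore

$$\int_{B(z,3\rho_3)}g^2\ge4\rho_1^3w_m^2\qquad\text{for every }z\in S_m. \tag{16}$$

The left side is at most $Q(B)\le a_k^2$, and $w_m\ge m^{-\nu}r^{3/4}$. So if $S_m$ is nonempty, then

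$$m^{-C}r^{15/2}\le(k!)^{12}\ell^6.$$

Since $\log k!=o(k^2)$, this says that $r\le\ell^{4/5-o(1)}$. For large $k$ we conclude that

$$\sup_{B'}|D|\le\ell_k^{3/4}\le\ell_{k+1}^{2/3},$$

which is the first bound in (11).

Next, integrate (16) over $z\in S_m$. Fubini's theorem gives

$$4\rho_1^3w_m^2\,|S_m|\le4(3\rho_3)^3Q(B),$$

and so

$$|S_m|\le m^C\,a_k^2\,\omega_*(r)^{-2}.$$

Also $|S_m|\le|B'|\le\ell^3$. Take the geometric mean of these two bounds, with weights $2/3$ and $1/3$:

$$\int_{S_m}|D|\le2r\,\ell\,\big(m^Ca_k^2\,\omega_*(r)^{-2}\big)^{2/3}\le m^C(k!)^8\,\ell^5\,2^{-\frac43m^{2/3}}.$$

The powers of $r$ cancel because the exponent in $\omega_*$ is $3/4$.

In the range (12) we have $\frac43m^{2/3}\ge k^{4/3}$. Summing over $m$ and adding the region where $|D|<2\ell^{5/2}$, we obtain

$$\int_{B'}|D|\le\ell^5\Big(k^C(k!)^8\,2^{-k^{4/3}}+2\ell^{1/2}\Big).$$

For large $k$ the right side is at most $\ell^5\,2^{-4k-2}=\ell_k^3\ell_{k+1}^2$. ∎

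## 6. Quiet balls are unlikely

**Proposition 7.** *For all large $k$, all $\delta\in(0,1]$ and every $k$-ball $B$,*

$$\mathbf P_\delta(G\cap\{B\text{ quiet}\})\le8/k.$$

*Proof.* Fix $\delta>0$, and let $p_k$ be the supremum of the left side over all $k$-balls. We will prove that, for large $k$,

$$p_k\le p_{k+1}+4k^{-2}. \tag{17}$$

This suffices. Indeed, $(j!)^{12}\ell_j^3\to0$, so (10) shows that $p_j=0$ for all $j$ beyond some index depending on $\delta$. Iterating (17) then gives $p_k\le4\sum_{j\ge k}j^{-2}\le8/k$.

Fix a $k$-ball $B$ and put $\theta=k^{-2}$. Tile its concentric half-radius ball $B'$ by

$$M=\Big(\frac{\ell_k}{4\ell_{k+1}}\Big)^3$$

balls of radius $2\ell_{k+1}$ with disjoint interiors. This is possible because $\ell_k/(4\ell_{k+1})$ is an integer. Note that

$$Ma_{k+1}=\frac{(k+1)^6}{64}\,a_k. \tag{18}$$

Let $\varphi_1,\dots,\varphi_M$ be the bumps of the tiles. Let $B_i$ be the $(k+1)$-ball concentric with the $i$-th tile, so that $\varphi_i=1$ on $B_i$.

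Set $N^i_t=Z_t(\varphi_i)$, and let $L^i$ be the local time of $N^i$ at zero. A process written without a time index is evaluated at the final time of $B$. By (7), the martingales $N^i$ are pairwise orthogonal, and

$$\langle N^i\rangle\ge Q(B_i),\qquad\sum_i\langle N^i\rangle\le Q(B).$$

Tanaka's formula gives

$$\sum_iL^i=\sum_i|N^i|-Y,\qquad Y_t=\sum_i\int_0^t\operatorname{sgn}(N^i_s)\,dN^i_s. \tag{19}$$

By orthogonality, $\langle Y\rangle\le Q(B)$.

We need two kinds of exceptional events. The first is

$$F=\{\langle Y\rangle\le a_k^2,\ |Y|>ka_k\}.$$

By (3), $\mathbf P_\delta(F)\le2e^{-k^2/2}\le\theta$. The second is

$$F_i=\{\langle N^i\rangle\ge a_{k+1}^2,\ L^i<\theta a_{k+1}\}.$$

By the Dambis–Dubins–Schwarz theorem, $L^i$ is the local time at zero of a Brownian motion, evaluated at time $\langle N^i\rangle$. Brownian local time is nondecreasing, and at time $a^2$ it has the law of $a|\xi|$ with $\xi$ standard normal. Hence

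$$\mathbf P_\delta(F_i)\le\mathbf P(|\xi|<\theta)\le\theta.$$

Now consider the event

$$\Omega_B=(G\cap\{B\text{ quiet}\})\setminus(E_B\cup F).$$

On $\Omega_B$, (8) and Proposition 6 give, for large $k$,

$$\sum_i|N^i|=\sum_i\Big|\int D\,H^*\varphi_i\Big|\le C\ell_{k+1}^{-2}\int_{B'}|D|\le C\ell_k^3\le a_k.$$

Also $\langle Y\rangle\le Q(B)\le a_k^2$ on $\Omega_B$, so $|Y|\le ka_k$. By (19),

$$\sum_iL^i\le(k+1)a_k.$$

By (18), for $k\ge64$ the number of indices $i$ with $L^i\ge\theta a_{k+1}$ is at most

$$\frac{(k+1)a_k}{\theta a_{k+1}}=\frac{64k^2}{(k+1)^5}\,M\le\theta M.$$

Take any other index $i$, and suppose that $F_i$ does not occur. Then $Q(B_i)\le\langle N^i\rangle<a_{k+1}^2$. Moreover $\sup_{B_i}|D|\le\ell_{k+1}^{2/3}$ by (11). So $B_i$ is quiet. We have shown that, almost surely,

$$(1-\theta)M\,1_{\Omega_B}\le\sum_{i=1}^M\big(1_{F_i}+1_{G\cap\{B_i\text{ quiet}\}}\big).$$

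Taking expectations gives $(1-\theta)\mathbf P_\delta(\Omega_B)\le\theta+p_{k+1}$, and therefore $\mathbf P_\delta(\Omega_B)\le p_{k+1}+2\theta$. Adding the probabilities of $E_B$ and $F$ proves (17). ∎

## 7. Proof of Theorem 1

Fix $R$ and $\rho_*$, then a large $k$ and a $k$-ball $B$. By (H), $\sigma$ is bounded and uniformly continuous. So there is $\varepsilon\in(0,1)$ such that $B$ is quiet whenever $\delta\le\varepsilon$ and $\sup_R|D|\le\varepsilon$. Proposition 7 and (9) give

$$\mathbf P_\delta\Big(\sup_R|u-v|\le\varepsilon\Big)\le\beta(\rho_*)+\frac8k\qquad(0<\delta\le\varepsilon). \tag{20}$$

By separability, we can partition $C(O)$ into countably many Borel sets $U_j$, each of diameter at most $\varepsilon$ for the seminorm $\sup_R|\cdot|$. Put $f_j(w)=\pi(w,U_j)$. By (20),

$$\sum_j\mathbf E\big[f_j(W)f_j(W')\big]=\sum_j\mathbf P_\delta(u\in U_j,\ v\in U_j)\le\beta(\rho_*)+\frac8k.$$

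For every bounded Borel function $f$ on $\mathcal W$, we have $f(W')\to f(W)$ in $L^2(\mu\otimes\mu)$ as $\delta\to0$. For bounded continuous $f$, this follows from dominated convergence. It extends to all bounded Borel $f$ by approximation in $L^2(\mu)$, because $W'$ has law $\mu$ for every $\delta$.

Fatou's lemma for the sum over $j$ now gives

$$\mathbf P_0(u=v\text{ on }R)\le\sum_j\mathbf E\big[f_j(W)^2\big]\le\beta(\rho_*)+\frac8k.$$

Let $k\to\infty$ and then $\rho_*\to0$. We obtain

$$\mathbf P_0(u=v\text{ on }R)=0. \tag{21}$$

Under $\mathbf P_0$, the fields $u$ and $v$ are conditionally independent given $W$, each with law $\pi(W,\cdot)$. The left side of (21) is therefore the expected sum of the squared masses of the atoms of the conditional law of $u|_R$. So almost surely there are no atoms. For a strong solution this conditional law would be a point mass. This proves part 1.

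Under $\mathbf P_0$ we have $W'=W$. By Lemma 5, $u$ and $v$ are solutions on one filtered space, driven by the same noise. Applying (21) to the countably many rectangles with rational corners proves part 2. ∎

## 8. Proof of Theorem 2

**Part 1.** Nondegeneracy is clear. The oscillation bounds follow from the classical argument for lacunary series, which we include.

For $|x-y|\le r$ with $r$ small,

$$|\sigma(x)-\sigma(y)|\le\sum_{n\ge0}\omega(\lambda^{-n})\min(2,\lambda^nr)\le C\omega(r). \tag{22}$$

To get the last inequality, split the sum at $\lambda^{-n}=r$. The two monotonicity properties in Section 2 bound both parts by geometric series. This proves the upper bound in (H), and also the Hölder statement for $\omega_*$.

For the lower bound, choose a Schwartz function $\kappa$ such that $\int\kappa(y)e^{i\xi y}\,dy$ equals 1 at $\xi=1$ and vanishes for $\xi\notin(1/\lambda,\lambda)$. For $r=\lambda^{-n}$ and any $a\in\mathbb R$,

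$$\int\big(\sigma(a+ry)-\sigma(a)\big)\kappa(y)\,dy=\tfrac12\,\omega(r)\,e^{ia/r}.$$

For small $r$, (22) gives $|\sigma(a+ry)-\sigma(a)|\le C(1+|y|)\omega(r)$ for all $y$. Choose $y_0\ge1$, independent of $a$ and $n$, so that the region $|y|>y_0$ contributes at most $\omega(r)/4$ to the integral. Then

$$\operatorname{osc}_{[a-y_0r,\,a+y_0r]}\sigma\ge\frac{\omega(r)}{4\|\kappa\|_{L^1}}.$$

Every short interval $I$ contains an interval of this form with $c|I|\le r\le|I|$. Hence $\operatorname{osc}_I\sigma\ge c\,\omega(|I|)$, and (H) holds with $A=1$.

**Part 2.** Put

$$\iota(\sigma)=\inf_{0<|I|\le1}|I|^{-\gamma}\operatorname{osc}_I\sigma.$$

A nondegenerate $\gamma$-Hölder function with $\iota(\sigma)>0$ satisfies (H) with $\omega(r)=r^\gamma$. The set of such functions is open, because $|\iota(\sigma)-\iota(\tilde\sigma)|\le[\sigma-\tilde\sigma]_\gamma$.

For density, consider the dyadic intervals $I=[a,b]$ of length at most 1. Let $\tau_I$ be the tent function of height 1 on $I$, and put

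$$c_I(f)=f\big(\tfrac{a+b}2\big)-\tfrac12\big(f(a)+f(b)\big).$$

Then $c_I(\tau_J)=1_{\{I=J\}}$ and $|c_I(f)|\le\operatorname{osc}_If$.

Given a nondegenerate $\gamma$-Hölder $\sigma$, choose signs $e_I\in\{-1,1\}$ with $e_Ic_I(\sigma)\ge0$, and set

$$S=\sum_Ie_I\,|I|^\gamma\,\tau_I.$$

The function $S$ is bounded, and

$$|S(x)-S(y)|\le\sum_{n\ge0}2^{-n\gamma}\min\big(2,\,2^{n+1}|x-y|\big)\le C|x-y|^\gamma.$$

For $\varepsilon>0$ and every dyadic $I$ of length at most 1,

$$\operatorname{osc}_I(\sigma+\varepsilon S)\ge\big|c_I(\sigma)+\varepsilon e_I|I|^\gamma\big|\ge\varepsilon|I|^\gamma.$$

Every interval of length $r\le1$ contains a dyadic interval of length at least $r/4$. Hence $\iota(\sigma+\varepsilon S)\ge4^{-\gamma}\varepsilon>0$. For small $\varepsilon$, the function $\sigma+\varepsilon S$ is nondegenerate, and it converges to $\sigma$ in the Hölder norm as $\varepsilon\to0$. ∎

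**Remark.** Theorems 1 and 2, together with [LXY], determine the critical Hölder exponent for nondegenerate coefficients. They do not determine the exact critical modulus of continuity: moduli between $r^{3/4}$ and $\omega_*(r)=r^{3/4-o(1)}$ remain to be classified.
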